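# Zeghib's conjecture and compact pseudo-Riemannian space forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zeghib conjectured that every closed anti-de Sitter manifold of dimension $2n+1\ge5$ comes, up to finite covers, from a lattice in $U(n,1)$. We prove the conjecture in every dimension $\ge7$ and disprove it in dimension $5$. We also show that $\mathbf H^{4,2}$, the smallest open case of Kobayashi's space form conjecture, has no compact quotient. Finally, we determine which complex and quaternionic pseudo-hyperbolic spaces have compact quotients.

## 1. Introduction

Let $\mathbf H^{p,q}$ be the space of negative lines in $\mathbb R^{p,q+1}$, with $p,q\ge1$. Define $\mathbf H^{p,q}_{\mathbb C}$ and $\mathbf H^{p,q}_{\mathbb H}$ in the same way. A *compact quotient*, or compact Clifford–Klein form, is a quotient by a discrete group $\Gamma$ of isometries acting properly and cocompactly. It is *standard* if a finite-index subgroup of $\Gamma$ lies in a connected reductive group acting properly. The two basic questions are which spaces have compact quotients and which groups $\Gamma$ occur.

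### Previous results

**Existence.** Standard compact quotients of $\mathbf H^{p,q}$ exist for $(p,q)=(2n,1),(4n,3),(8,7)$; see [Ku, KY]. Kobayashi's space form conjecture says that no other signature admits a compact quotient.

The strongest known obstruction is due to Kassel, Morita and Tholozan [KMT]. It extends work of Calabi–Markus, Wolf, Kulkarni, Kobayashi, Benoist, Tholozan and Morita, and says that $p$ must be divisible by an explicit power of $2$ that is at least $2^{\lfloor q/2\rfloor}$. The first cases left open are
$$(p,q)=(4,2),\ (8,2),\ (8,4),\ (8,5),\ (8,6).$$
For $\mathbf H^{4,2}$, Li [Li] recently excluded groups contained in $G_{2(2)}$. Over $\mathbb C$ and $\mathbb H$, [KMT] gives divisibility conditions that leave infinitely many cases open.

**The groups.** Bocheński and Tralle [BT] excluded solvable $\Gamma$ for most symmetric spaces; the odd-dimensional anti-de Sitter spaces $\mathbf H^{2n,1}$ are among their exceptions. For the spaces considered here, Kassel and Tholozan [KT] later proved that $\Gamma$ is word hyperbolic and Anosov.

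By work of Klingler, Kulkarni–Raymond and Zeghib, every closed Lorentzian manifold of curvature $-1$ is, up to finite covers, a compact quotient of some $\mathbf H^{2n,1}$; see [B+, §2.2]. Non-standard quotients exist for $n=1$ [Go]. Zeghib [Ze] conjectured that for $n\ge2$ the group $\Gamma$ is always virtually conjugate to a lattice in $U(n,1)$; see also [B+, Question 2.1]. It was known that standard quotients have no non-standard deformations for $n\ge2$, and that a counterexample would be Zariski dense.

### New results

The first two theorems settle Zeghib's conjecture.

**Theorem A.** *There is a smooth complex projective surface $S$ with $c_1^2=1024$ and $c_2=344$, and a Zariski-dense embedding $\pi_1S\hookrightarrow PO_0(4,2)$, such that $\pi_1S$ acts freely, properly and cocompactly on $\mathbf H^{4,1}$. The quotient is a circle bundle over $S$. No finite-index subgroup of $\pi_1S$ is isomorphic to a uniform lattice in $U(2,1)$.*

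**Theorem B.** *Let $n\ge3$. If a discrete group $\Gamma\subset O(2n,2)$ acts properly and cocompactly on $\mathbf H^{2n,1}$, then a finite-index subgroup of $\Gamma$ is conjugate to a uniform lattice in $U(n,1)$.*

The next two concern existence.

**Theorem C.** *For even $p\ge4$, the space $\mathbf H^{p,p-2}$ has no compact quotient. In particular, $\mathbf H^{4,2}$ and $\mathbf H^{8,6}$ have none.*

This answers the question about $\mathbf H^{4,2}$ posed in [KMT], and completes the space form conjecture in dimensions $p+q\le9$. It also disproves the conjecture of Kobayashi–Yoshino, stated in [KMT], that a reductive homogeneous space has compact quotients whenever it has local geometric fibrations. Indeed, $\mathbf H^{4,2}$ has such fibrations [KMT].

**Theorem D.** *The space $\mathbf H^{p,q}_{\mathbb C}$ has a compact quotient if and only if $q=1$ and $p$ is even. The space $\mathbf H^{p,q}_{\mathbb H}$ never has one.*

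This proves the complex and quaternionic versions of the space form conjecture. We do not settle the real version in general; its smallest open case is now $\mathbf H^{8,2}$.

Section 2 proves Theorem A. It combines a branched cover in the style of Hirzebruch [Hi] with Simpson's uniformization method [Si]. Higgs bundles were used to construct anti-de Sitter $3$-manifolds in [AL]. Sections 3–5 prove the other theorems by studying the limit set of $\Gamma$. The main tools there are an estimate modelled on Sullivan's shadow lemma and the differential of Rumin's contact complex [Ru].

## 2. A non-standard closed anti-de Sitter 5-manifold

### 2.1. The surface

Let $Z$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at the eight points $(x,y)$ with $x^2=y^2=\pm1$. Let $H$ be the pull-back of the class of bidegree $(1,1)$. Consider three reduced divisors on $Z$:

- $E$, the sum of the eight exceptional curves;
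- $F$, the strict transform of the eight lines given by $x^4=1$ or $y^4=1$;
- $R$, the strict transform of the four curves $x=\pm y$ and $xy=\pm1$.

Two of the lines and two of the four curves pass through each blown-up point, with distinct tangents. Hence $F\sim R\sim4H-2E$. The divisors $F$ and $R$ are disjoint, and $E+F+R$ has simple normal crossings. It has $44$ nodes:

- $16$ in $E\cap R$ and $16$ in $E\cap F$;
- $8$ between vertical and horizontal lines;
- $2$ between $x=y$ and $x=-y$, and $2$ between $xy=1$ and $xy=-1$.

Put $u=\frac{x^2-1}{x^2+1}$ and $u'=\frac{y^2-1}{y^2+1}$, and let
$$g_1=u\,\frac{x-y}{x+y},\qquad g_2=u'\,\frac{xy-1}{xy+1},\qquad g_3=\frac{(x-y)(x-i)}{(xy-1)(x+i)}.$$
Let $S$ be the normalization of $Z$ in the field obtained by adjoining cube roots of $u,u'$ and square roots of $g_1,g_2,g_3$. The inertia group of a curve is generated by the vector of orders of these functions along it:

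| curve | $(u,u')$ mod 3 | $(g_1,g_2,g_3)$ mod 2 | ramification index |
|---|---|---|---|
| vertical line in $F$ | $(\pm1,0)$ | $(1,0,*)$ | 6 |
| horizontal line in $F$ | $(0,\pm1)$ | $(0,1,0)$ | 6 |
| component of $E$ | $\pm(1,1)$ | $0$ | 3 |
| $x=y$; $x=-y$ | $0$ | $(1,0,1)$; $(1,0,0)$ | 2 |
| $xy=1$; $xy=-1$ | $0$ | $(0,1,1)$; $(0,1,0)$ | 2 |

These vectors generate $(\mathbb Z/3)^2\times(\mathbb Z/2)^3$, so $S\to Z$ has degree $72$. At each node the two inertia groups intersect trivially. The cover is therefore locally of the form $(s,t)\mapsto(s^a,t^b)$, and $S$ is smooth.

We have $\chi(Z)=12$. With the nodes removed, each of $E,F,R$ has Euler characteristic $-16$. The complement of $E+F+R$ has Euler characteristic $16$. Thus
$$c_2(S)=72\Big(16-16\big(\tfrac13+\tfrac16+\tfrac12\big)+\tfrac{16}6+\tfrac{16}{18}+\tfrac8{36}+\tfrac44\Big)=344 .$$

Use the same letters for the pull-backs of divisors to $S$, so that $H^2=144$, $E^2=-576$ and $H\cdot E=0$. The ramification formula gives
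$$K_S\equiv(-2H+E)+\tfrac23E+\tfrac56F+\tfrac12R\equiv\tfrac{10}3H-E\equiv\tfrac43H+\tfrac12F.$$
So $K_S^2=1024$. The divisor $F$ is nef, since it is linearly equivalent to the disjoint divisor $R$. It has positive degree on every curve on which $H$ has degree zero. By Nakai's criterion, $K_S$ is ample.

Let $M$ be the divisor of the rational section $dx\,dy$ of $\operatorname{Sym}^2\Omega^1_S$. This section has double poles over $x=\infty$ and $y=\infty$. It does not vanish along $R$, since its restriction to $R$ is nonzero. Along $F$ it vanishes to order $5$. Along $E$ we can write $x-x_0=s^3$ and $y-y_0=s^3t$, so it vanishes to order $4$. Hence
$$M\equiv-2H+\tfrac56F+\tfrac43E\equiv\tfrac43H-\tfrac13E,\qquad M^2=192,\qquad K_S\cdot M=448 .$$
The section defines a holomorphic, generically nondegenerate symmetric form
$$Q:\operatorname{Sym}^2T_S\to\mathcal O(-M).$$

### 2.2. A projectively flat connection

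Define a system of Hodge bundles by
$$\mathcal E=\mathcal E_0\oplus\mathcal E_1\oplus\mathcal E_2=\mathcal O\oplus T_S\oplus\mathcal O(-M),\qquad \Phi_v(f,w,\nu)=(0,\,fv,\,Q(v,w)).$$
The symmetry of $Q$ gives $\Phi\wedge\Phi=0$.

We use the following result of Simpson [Si, Theorem 1, Proposition 3.4 and §8]. Consider a system of Hodge bundles of rank $d$ on a polarized surface. Suppose that every graded $\Phi$-invariant subsheaf of intermediate rank has smaller slope, and that $2d\,c_2=(d-1)c_1^2$. Then there is a Hermitian metric, with orthogonal summands and Chern connection $\nabla$, for which
$$D=\nabla+\Phi+\Phi^*$$
is projectively flat.

We check the hypotheses with polarization $K_S$. First,
$$8c_2(\mathcal E)=8(344+448)=6336=3(1024+896+192)=3c_1(\mathcal E)^2 .$$
The slope of $\mathcal E$ is $-1472/4=-368$. Since $Q$ is generically nondegenerate, the saturated graded invariant subsheaves of intermediate rank are
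$$\mathcal E_2,\qquad T_S\oplus\mathcal E_2,\qquad \mathcal A\oplus\mathcal E_2\quad(\mathcal A\subset T_S\text{ of rank one}).$$
By the Aubin–Yau theorem $S$ is Kähler–Einstein, so $T_S$ is semistable and $\deg\mathcal A\le-512$. The three slopes are therefore $-448$, $-1472/3$, and at most $-480$. Each is less than $-368$, so Simpson's theorem applies.

Reverse the sign of the metric on $\mathcal E_0\oplus\mathcal E_2$. The resulting Hermitian form has signature $(2,2)$ and is $D$-parallel. We obtain a holonomy representation
$$\rho:\pi_1S\to PU(2,2)\cong PO_0(4,2).$$

### 2.3. A pointwise estimate

Work locally and twist by $(\det\mathcal E)^{-1/4}$, so that $D$ is flat. Choose unitary frames $e_0$ of $\mathcal E_0$, $(e_1,e_2)$ of $\mathcal E_1$ and $e_3$ of $\mathcal E_2$, with $e_0\wedge e_1\wedge e_2\wedge e_3$ parallel. Then
$$\Phi e_0=\omega_1e_1+\omega_2e_2,\qquad \Phi e_j=\phi_je_3,\qquad \phi_j=\sum_kQ_{jk}\omega_k\quad(j=1,2).$$
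Here $(\omega_1,\omega_2)$ is a coframe of type $(1,0)$ and $(Q_{jk})$ is symmetric. The function $\delta=|\det(Q_{jk})|$ is globally defined: it is the norm of the holomorphic section $\det Q$ of $\mathcal O(2K_S-2M)$.

**Lemma 2.1.** *We have $\delta<1$ everywhere.*

*Proof.* Put $\omega=i\sum\omega_j\wedge\bar\omega_j$ and $\beta=i\sum\phi_j\wedge\bar\phi_j$. Flatness of $D$ shows that the curvature forms $iF_\nabla$ of $\mathcal E_0$, $\mathcal E_2$ and $\det\mathcal E_1$ are $\omega$, $-\beta$ and $\beta-\omega$.

Since $T_S=\operatorname{Hom}(\mathcal E_0,\mathcal E_1)$ and $\mathcal O(M)=\operatorname{Hom}(\mathcal E_2,\mathcal E_0)$, the curvature forms of $K_S$ and $\mathcal O(M)$ are $3\omega-\beta$ and $\omega+\beta$. Where $\delta\ne0$ we therefore have $i\partial\bar\partial\log\delta=2(\beta-\omega)$, and so
$$\operatorname{tr}_\omega(i\partial\bar\partial\log\delta)=2\Big(\sum|Q_{jk}|^2-2\Big)\ge4(\delta-1)\ge4\log\delta .$$
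If $\max\delta\ge1$, the strong maximum principle makes $\delta$ constant. But $\det Q$ has a zero, because $(K_S-M)\cdot K_S\neq0$. ∎

### 2.4. Proof of Theorem A

Identify $\mathbb R^{4,2}$ with the fixed space of the antilinear Hodge star on $\Lambda^2\mathbb C^{2,2}$, equipped with minus the induced form. The vectors
$$n_z=z\,e_0\wedge e_3+\bar z\,e_1\wedge e_2\qquad(z\in\mathbb C)$$
form a negative definite plane $\Pi$, independent of the frame. The circles $\mathbb P(\Pi)$ form a bundle $Y\to S$. Let $\hat Y$ be its pull-back to the universal cover $\tilde S$. The flat structure gives a $\rho$-equivariant map
$$\operatorname{dev}:\hat Y\to\mathbf H^{4,1}.$$
It sends each fibre diffeomorphically onto a closed timelike geodesic.

Take $|z|=1$. The components of $Dn_z$ along $e_1\wedge e_3$ and $e_2\wedge e_3$ are the $(1,0)$-forms $z\omega_1+\bar z\phi_2$ and $z\omega_2-\bar z\phi_1$. Since $Q_{12}=Q_{21}$,
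$$(z\omega_1+\bar z\phi_2)\wedge(z\omega_2-\bar z\phi_1)=\big(z^2+\bar z^2\det(Q_{jk})\big)\,\omega_1\wedge\omega_2 .$$
This is nonzero by Lemma 2.1. Thus $D_vn_z\notin\Pi$ for every nonzero tangent vector $v$ of $S$, and $\operatorname{dev}$ is a local diffeomorphism.

So $Y$ is a closed Lorentzian manifold of constant curvature. By Klingler's theorem [Kl] it is geodesically complete, and hence $\operatorname{dev}$ is a covering. The space $\mathbf H^{4,1}$ deformation retracts onto any of the circles $\mathbb P(\Pi)$. Therefore $\operatorname{dev}$ is surjective on fundamental groups, so it is a diffeomorphism. It follows that $\rho$ is injective and that $\pi_1S$ acts freely, properly and cocompactly on $\mathbf H^{4,1}$.

The inclusion of a fibre in $\hat Y$ is a homotopy equivalence, so $S$ is aspherical. Suppose that a finite-index subgroup of $\pi_1S$ were isomorphic to a uniform lattice in $U(2,1)$. Then a finite cover of $S$ would be homotopy equivalent to a compact ball quotient, and would satisfy $\chi=3|\operatorname{sign}|$. But
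$$\chi(S)=344,\qquad 3\operatorname{sign}(S)=c_1^2-2c_2=336 .$$
So there is no such subgroup. Zariski density now follows from Lemma 3.2 below. ∎

## 3. The limit set

Let $p>r\ge2$ and $m=p-r$. Put $V=\mathbb R^{p,r}$ and $G=O(V)$, and let $\mathcal F$ be the manifold of isotropic $r$-planes in $V$. Two such planes are transverse exactly when they intersect trivially.

Let $\Gamma\subset G$ be discrete and act properly and cocompactly on $\mathbf H^{p,r-1}$. We may assume that $\Gamma\subset SO_0(p,r)$. We use the following theorem, stated together with standard properties of Anosov boundary maps.

**Theorem (Kassel–Tholozan [KT, §1.5]).** *The group $\Gamma$ is word hyperbolic, $\partial\Gamma$ has covering dimension $p-1$, and $\Gamma$ is Anosov with respect to $\mathcal F$. In particular, $\partial\Gamma$ is equivariantly homeomorphic to a set $\Lambda\subset\mathcal F$ of pairwise transverse planes. The attracting point of an infinite-order element is the sum of its generalized eigenspaces for eigenvalues of modulus $>1$.*

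The action of $\Gamma$ on $\Lambda$ is minimal, and the attracting points are dense.

### 3.1. First consequences

Fix an orthogonal splitting $V=\mathbb R^p\oplus\mathbb R^r$ into definite subspaces. Each $x\in\mathcal F$ is the graph of a linear isometric embedding $f_x:\mathbb R^r\to\mathbb R^p$.

**Lemma 3.1.** *For each unit vector $v\in\mathbb R^r$, the map $x\mapsto f_xv$ is a homeomorphism $\Lambda\to S^{p-1}$. Hence every nonzero null vector lies in exactly one plane of $\Lambda$.*

*Proof.* The map is injective by transversality. Its image has dimension $p-1$, so it has an interior point. By minimality, $\Lambda$ is a closed $(p-1)$-manifold. Invariance of domain gives surjectivity. ∎

The next lemma is due to Zeghib [Ze]. We include a short proof.

**Lemma 3.2.** *If $r=2$ and $p=2n\ge4$, then $\Gamma$ is either Zariski dense or virtually conjugate to a uniform lattice in $U(n,1)$.*

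*Proof.* Suppose that a finite-index subgroup preserves a subspace $W$ with $0\ne W\ne V$. By minimality and semicontinuity, $\dim(x\cap W)$ is constant on $\Lambda$. It is not $2$, since null vectors span $V$. If it is $1$, then $\Lambda$ embeds in $\mathbb P(W)$, so $\dim W\ge p$. This cannot hold for both $W$ and $W^\perp$. One of them, say $W$, therefore contains no nonzero null vector and is definite.

The subgroup acts boundedly on $W$. Hence $W$ is orthogonal to every attracting plane, and so to every null vector. This is absurd.

The identity component of the Zariski closure thus acts irreducibly. By [DL, Theorem 1], a connected irreducible subgroup of $SO(2n,2)$ is either $SO_0(2n,2)$ or conjugate into $U(n,1)$. The group $U(n,1)$ acts transitively on $\mathbf H^{2n,1}$ with compact stabilizers, which gives the lemma. ∎

### 3.2. Coordinates

Now write $V=\mathbb R^r\oplus\mathbb R^m\oplus\mathbb R^r$, with quadratic form $2v\cdot w+|a|^2$ on vectors $(v,a,w)$. Let $\infty=\{(0,0,w)\}$. The planes transverse to $\infty$ form a chart $N\subset\mathcal F$. They are the planes
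$$\{(v,Av,Bv):v\in\mathbb R^r\},\qquad B+B^T+A^TA=0 .$$
An element $h$ of the stabilizer $P$ of $\infty$ acts by
$$h(A,B)=(A_0+uAg,\ B_0-A_0^TuAg+g^TBg).\tag{1}$$
Here $(A_0,B_0)\in N$, $u\in O(m)$ and $g\in GL_r(\mathbb R)$, and $h$ restricts to $g^T$ on the plane $\infty$.

For a unit vector $v$, define
$$\pi_v:N\to\mathbb R^m\times v^\perp,\qquad \pi_v(A,B)=(Av,\operatorname{pr}_{v^\perp}Bv).$$
The target parametrizes the null vectors with first component $v$.

Put $v'=gv/|gv|$. By (1), $\pi_v\circ h=\bar h\circ\pi_{v'}$ for a diffeomorphism $\bar h$. Its derivative is block triangular. The diagonal blocks are $|gv|u$ and the map $|gv|g^T:v'^\perp\to v^\perp$. The restriction of $g^T$ to $v'^\perp$ has determinant of modulus $|\det g|/|gv|$, so
$$|\operatorname{Jac}\bar h|=|gv|^{p-2}|\det g|.\tag{2}$$

Choose the coordinates so that $\infty\in\Lambda$, and put $\Lambda'=\Lambda\setminus\{\infty\}\subset N$. Let $K\subset G$ be the maximal compact subgroup preserving the Euclidean norm of these coordinates. Let $d$ be a $K$-invariant metric on $\mathcal F$, and let
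$$K_0=\{\kappa\in K:\infty\in\kappa\Lambda\}.$$

**Lemma 3.3.** *For $\kappa\in K_0$, the map $\pi_v$ is a homeomorphism from $\kappa\Lambda\setminus\{\infty\}$ onto $\mathbb R^m\times v^\perp$. For $x=(A,B)$ in this set, a bound on any one of*
$$1/d(x,\infty),\qquad\|A\|+\|B\|,\qquad|\pi_v(x)|$$
*gives bounds on the other two, uniformly in $\kappa$ and $v$.*

*Proof.* The map is a continuous bijection by Lemma 3.1. The set $\{x\in K_0\Lambda:d(x,\infty)\ge\varepsilon\}$ is compact and lies in $N$, so the first quantity controls the second. The second clearly controls the third. If the third is bounded, then $x$ contains the bounded vector $(v,Av,Bv)$, which is at distance $1$ from the plane $\infty$. This controls the first. In particular, the bijection is proper. ∎

Let $\mu_v$ be the Radon measure on $\Lambda'$ obtained by pulling back Lebesgue measure by $\pi_v$. It has full support.

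### 3.3. Shadows

Let $P_1\subset P$ be the subgroup defined by $ge_1\in\mathbb R_{>0}e_1$. By the Iwasawa decomposition, each $\gamma\in\Gamma$ can be written as $\gamma=h_\gamma\kappa_\gamma$ with $h_\gamma\in P_1$ and $\kappa_\gamma\in K$. Then $h_\gamma^{-1}\Lambda=\kappa_\gamma\Lambda$, so $\kappa_\gamma\in K_0$. Let $g_\gamma$ be the matrix $g$ associated with $h_\gamma$ in (1).

Define the *shadow*
$$O_\varepsilon(\gamma)=\{x\in\Lambda:d(\gamma^{-1}x,\gamma^{-1}\infty)\ge\varepsilon\}=\{x\in\Lambda:d(h_\gamma^{-1}x,\infty)\ge\varepsilon\}.$$
Take $\varepsilon$ small. By Lemma 3.3, the sets $\pi_{v'}(h_\gamma^{-1}O_\varepsilon(\gamma))$ contain the unit ball and are uniformly bounded. So (2) gives
$$\mu_v(O_\varepsilon(\gamma))\asymp|g_\gamma v|^{p-2}|\det g_\gamma|,\tag{3}$$
with constants that depend on $\varepsilon$ but not on $\gamma$ or $v$.

Given a compact set $J\subset\Lambda'$, choose a geodesic ray in a Cayley graph from $1$ to each point of $J$. Let $\Gamma_k$ be the finite set of $k$-th vertices of these rays.

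**Lemma 3.4.** *For every sufficiently small $\varepsilon$, the shadows $O_\varepsilon(\gamma)$, $\gamma\in\Gamma_k$, have the following properties.*

1. *They cover $J$, and each of them meets $J$.*
2. *If $O_\varepsilon(\gamma)$ meets $O_\varepsilon(\gamma')$, then $\gamma^{-1}\gamma'$ lies in a finite set independent of $k$. In particular, the covers have bounded multiplicity.*
3. *As $k\to\infty$, their diameters and the norms $\|g_\gamma\|$ tend to zero uniformly.*

*Proof.* In a hyperbolic group, $d(\gamma^{-1}x,\gamma^{-1}\infty)$ is bounded below exactly when $\gamma$ lies within bounded distance of a geodesic from $\infty$ to $x$. Since $J$ is compact and misses $\infty$, the ray from $1$ to $x\in J$ stays uniformly close to such a geodesic. This proves (1). It also shows that a Busemann function centred at $\infty$ equals $k+O(1)$ on $\Gamma_k$.

If two shadows contain $z$, then $\gamma$ and $\gamma'$ are both close to a geodesic from $\infty$ to $z$. Their Busemann levels differ by $O(1)$. This proves (2).

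Suppose that $\gamma$ lies on the ray to $x$ and that $z\in O_\varepsilon(\gamma)$. The geodesics from $\infty$ to $x$ and to $z$ stay close until they pass $\gamma$, so $(x|z)_1\ge k-O(1)$. Hence the diameters tend to zero, and for large $k$ all the shadows lie in a fixed compact subset of $N$. Finally, by (1) of §3.2, the image of $O_\varepsilon(\gamma)$ under $(A,B)\mapsto Av$ contains a ball of radius $|g_\gamma v|$. So $\|g_\gamma\|\to0$. ∎

## 4. Non-existence

### Proof of Theorem C

Here $m=1$ and $r=p-1$ is odd. Suppose that two points of $N$ have the same $A$. Their matrices $B$ differ by a skew-symmetric matrix of odd size, which has a kernel. The two planes therefore intersect nontrivially. It follows that
$$A:\kappa\Lambda\setminus\{\infty\}\to\mathbb R^r$$
is injective for every $\kappa\in K_0$.

By Lemma 3.3, the maps $A\circ(\pi_{e_1}|_{\kappa\Lambda\setminus\{\infty\}})^{-1}$ embed the closed unit ball of $\mathbb R^{p-1}=\mathbb R^r$ in $\mathbb R^r$, and depend continuously on $\kappa$. Such an embedding has degree $\pm1$ over a small ball around the image of the centre. That ball stays in the image for nearby $\kappa$. By compactness of $K_0$, the volumes of the images are bounded below. Formula (1) then gives
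$$\operatorname{vol}A(O_\varepsilon(\gamma))\ge c\,|\det g_\gamma|$$
for some $c>0$.

Choose a compact set $J\subset\Lambda'$ with $\mu_{e_1}(J)>0$. For large $k$, the sets $A(O_\varepsilon(\gamma))$, $\gamma\in\Gamma_k$, lie in a fixed bounded set. They have bounded multiplicity because $A$ is injective. So $\sum_{\Gamma_k}|\det g_\gamma|$ is bounded. By (3),
$$0<\mu_{e_1}(J)\le C\max_{\Gamma_k}\|g_\gamma\|^{p-2}\sum_{\Gamma_k}|\det g_\gamma|\longrightarrow0 .$$
This is a contradiction. ∎

### Proof of Theorem D

Uniform lattices in $Sp(n,1)$ give the known compact quotients of $\mathbf H^{2n,1}_{\mathbb C}$ [KY].

Conversely, let $\mathbb K$ be $\mathbb C$ or $\mathbb H$, put $e=\dim_{\mathbb R}\mathbb K$, and suppose that $\Gamma\subset U(p,q+1;\mathbb K)$ gives a compact quotient. The divisibility conditions of [KMT, Theorem 1.6] imply $2^q\mid p$ over $\mathbb C$ and $4^q\mid p$ over $\mathbb H$. This settles the complex case $q=1$, and gives $p>q+1$ in all the other cases.

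The unit quadric fibres over $\mathbf H^{p,q}_{\mathbb K}$ with compact fibres. So $\Gamma$ acts properly and cocompactly on the real space $\mathbf H^{ep,\,e(q+1)-1}$, and Section 3 applies. The attracting planes are $\mathbb K$-subspaces, and by density so are all planes of $\Lambda$. Thus every $f_x$ is $\mathbb K$-linear.

Let $\tau$ be the tautological line bundle over $\mathbb{KP}^q$, and let $\mathcal N=\operatorname{Hom}_{\mathbb K}(\tau,\mathbb K^p)$. By Lemma 3.1, the map
$$\mathbb{KP}^q\times\Lambda\to S(\mathcal N),\qquad(\ell,x)\mapsto f_x|_\ell,$$
is a fibre-preserving homeomorphism onto the unit sphere bundle, and $\Lambda\cong S^{ep-1}$.

The stable tangent bundle of $S(\mathcal N)$ is the pull-back of $T\mathbb{KP}^q\oplus\mathcal N$. Pull-back is injective on cohomology, since the bundle has a section. Novikov's topological invariance of rational Pontryagin classes [No] therefore gives $p_1(\mathcal N)=0$ in rational cohomology.

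Over $\mathbb C$, however, $p_1(\mathcal N)=p\,c_1(\tau)^2$, which is nonzero for $q\ge2$. Over $\mathbb H$, we have $p_1(\mathcal N)=-2p\,c_2(\tau)$, which is nonzero for $q\ge1$. ∎

## 5. Rigidity in dimension at least seven

Now let $r=2$ and $m=2n-2\ge4$. By Lemma 3.2, Theorem B will follow if we derive a contradiction from the assumption that **$\Gamma$ is Zariski dense**.

We first show that most shadows are very eccentric. As a result, a certain class of differential forms contributes nothing when integrated over smooth approximations of $\Lambda$. We then construct an exact form that is positive modulo this class.

### 5.1. Most shadows are eccentric

Let $s_1(\gamma)\ge s_2(\gamma)$ be the singular values of $g_\gamma$.

**Proposition 5.1.** *For every compact $J\subset\Lambda'$, we have $\sum_{\gamma\in\Gamma_k}s_1^m s_2^2\to0$ as $k\to\infty$.*

*Proof.* Fix a small $\varepsilon$ and write $O(\gamma)=O_\varepsilon(\gamma)$. Put $w(\gamma)=s_1^{m+1}s_2$ and $\mu=\mu_{e_1}+\mu_{e_2}$. By (3),
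$$\mu(O(\gamma))\asymp w(\gamma),\qquad \frac{\mu_v(O(\gamma))}{\mu(O(\gamma))}\asymp\Big(\frac{|g_\gamma v|}{s_1(\gamma)}\Big)^m.\tag{4}$$
By Lemma 3.4, $\sum_{\Gamma_k}w(\gamma)$ is bounded.

Fix $\delta>0$, and call $\gamma$ *round* if $s_2\ge\delta s_1$. Since $s_1^ms_2^2=w\,s_2/s_1$ and $\delta$ is arbitrary, it suffices to show that the sum of $w(\gamma)$ over round $\gamma\in\Gamma_k$ tends to zero.

By (4), there is $\tau>0$ such that
$$\mu_v(O(\gamma))\ge3\tau\,\mu(O(\gamma))$$
for all round $\gamma$ and all unit $v$. Again by (4), we can choose $L$ so large that
$$|g_\gamma v|\le2s_1(\gamma)/L\quad\Longrightarrow\quad\mu_v(O(\gamma))\le\tau\,\mu(O(\gamma)).$$
Let $\mathcal V$ be a finite $1/L$-dense subset of the unit circle.

Call the ratio of the singular values of a linear map on a plane its *distortion*. Since $\Gamma$ is Zariski dense, it contains an element that is proximal on $V$ [Pr]. Given $y\in\Lambda$, irreducibility provides a conjugate of this element whose repelling hyperplane does not contain $y$. Its powers have unbounded distortion on $y$. By compactness, there is a finite set $\Psi\subset\Gamma$ such that, for every $y\in\Lambda$, some $\psi\in\Psi$ makes the distortion of $\psi^{-1}|_y$ exceed $L/\delta$.

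The distortion of $\gamma^{-1}|_\infty$ is $s_1(\gamma)/s_2(\gamma)$. For round $\gamma$, take $y=\gamma^{-1}\infty$. We obtain $\psi\in\Psi$ with $s_1(\gamma\psi)/s_2(\gamma\psi)\ge L$. Some $v\in\mathcal V$ then satisfies $|g_{\gamma\psi}v|\le2s_1(\gamma\psi)/L$.

The element $h_\gamma^{-1}h_{\gamma\psi}$ lies in the compact set $K\Psi K$, so $w(\gamma\psi)\asymp w(\gamma)$. Hence the signed measure $\nu_v=\mu_v-2\tau\mu$, defined on compact subsets of $\Lambda'$, satisfies
$$\nu_v(O(\gamma))\ge c\,w(\gamma),\qquad\nu_v(O(\gamma\psi))\le-c\,w(\gamma),$$
with $c>0$ independent of $\gamma$. Since $\Psi$ is finite, both shadows lie in $O_{\varepsilon'}(\gamma)$ for a fixed $\varepsilon'>0$. Therefore
$$c\sum_{\substack{\gamma\in\Gamma_k\\ \text{round}}}w(\gamma)\le\sum_{v\in\mathcal V}\sum_{\gamma\in\Gamma_k}\min\big\{\nu_v^+(O_{\varepsilon'}(\gamma)),\ \nu_v^-(O_{\varepsilon'}(\gamma))\big\}.$$

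The measures $\nu_v^+$ and $\nu_v^-$ are mutually singular. On a compact neighbourhood of $J$ they are carried, up to arbitrarily small mass, by two disjoint compact sets. For large $k$, no shadow meets both sets. By bounded multiplicity, the right-hand side tends to zero. ∎

**Corollary 5.2.** *Some subspace $W\subset V$ of signature $(3,2)$ contains exactly one plane of $\Lambda$.*

*Proof.* Let $A'\in\mathbb R^{2(m-1)}$ consist of the last $m-1$ rows of $A$. On $O_\varepsilon(\gamma)$, formula (1) confines each row to an ellipse of area $O(s_1s_2)$. Since $m\ge4$, for $s_1\le1$ we get
$$\operatorname{vol}A'(O_\varepsilon(\gamma))\le C(s_1s_2)^{m-1}\le Cs_1^ms_2^2 .$$
By Proposition 5.1, $A'(\Lambda')$ has measure zero. Choose $A_0'$ outside it, and put
$$W=\{(v,a,w):(a_2,\dots,a_m)=A_0'v\}.$$
This subspace has signature $(3,2)$. It contains $\infty$ and no plane of $\Lambda'$. ∎

### 5.2. A Stokes formula

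On $N$, use the coordinates $a=Ae_1$, $b=Ae_2$ and $t=-B_{21}$. Put
$$\theta=dt-b\cdot da,\qquad X_j=\partial_{a_j}+b_j\partial_t,\qquad X'_j=\partial_{b_j},\qquad Y_j=\ell_1X_j+\ell_2X'_j,$$
where $\ell=(\ell_1,\ell_2)$ is a parameter. The form $-\theta$ is the $(2,1)$ entry of the skew-symmetric matrix $dB+A^TdA$. So (1) gives
$$h^*\theta=(\det g)\,\theta,\qquad h^*dA=u\,dA\,g.\tag{5}$$

Call an $(m+1)$-form *vertical* if it can be written as $\theta\wedge\beta$. Its *symbol* is $\beta(Y_1,\dots,Y_m)$, a homogeneous polynomial of degree $m$ in $\ell$ whose coefficients are functions. Call a vertical form *negligible* if its symbol is zero.

Negligibility does not depend on the choice of coordinates on $V$. Indeed, $\ker\theta$ is the $G$-invariant distribution $\operatorname{Hom}(x,x^\perp/x)$. Moreover, as $\ell\neq0$ varies, the spans of $Y_1,\dots,Y_m$ at $x$ are exactly the tangent spaces of the submanifolds $\{y\in\mathcal F:y\supset l\}$, for lines $l\subset x$.

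The form
$$\Omega_0=dt\wedge da_1\wedge\dots\wedge da_m=\theta\wedge da_1\wedge\dots\wedge da_m$$
is vertical, with symbol $\ell_1^m$.

**Proposition 5.3.** *Let $\alpha$ be a smooth $m$-form and $f$ a smooth function, both compactly supported in $N$. Suppose that $\Omega=d\alpha-f\Omega_0$ is negligible on a neighbourhood of $\Lambda'$. Then $\int f\,d\mu_{e_1}=0$.*

*Proof.* The map $\pi=(a,t):N\to\mathbb R^{m+1}$ agrees with $\pi_{e_1}$ up to the sign of the last coordinate. It is an affine bundle, and $P_1$ acts on it by automorphisms. The set $\Lambda'$ is the image of a continuous section $\sigma$. Choose an open ball $U$ containing the projections of the supports of $\alpha$ and $f$, and take $J=\sigma(\bar U)$.

By Lemma 3.3, there is a closed ball $D$ with $\pi(O_\varepsilon(\gamma))\subset\bar h_\gamma D$ for all $\gamma$. Choose a compactly supported smooth function $\chi\ge0$ equal to $1$ near $D$. By the same lemma, $\bar h_\gamma(\operatorname{supp}\chi)\subset\pi(O_{\varepsilon'}(\gamma))$ for a fixed $\varepsilon'>0$.

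Let $o$ be the section $b=0$. Taking affine combinations in the fibres, define
$$\sigma_k=\frac{\sum_{\gamma\in\Gamma_k}(\chi\circ\bar h_\gamma^{-1})\,(h_\gamma\circ o\circ\bar h_\gamma^{-1})}{\sum_{\gamma\in\Gamma_k}\chi\circ\bar h_\gamma^{-1}} .$$
This is a smooth section near $\bigcup_{\Gamma_k}\bar h_\gamma D$, a set containing $\bar U$.

For $\gamma\in\Gamma_k$, put $\sigma_{k,\gamma}=h_\gamma^{-1}\circ\sigma_k\circ\bar h_\gamma$. On $D$, it is given by the same formula with the elements $h_\gamma^{-1}h_{\gamma'}$, $\gamma'\in\Gamma_k$. By Lemma 3.4(2), boundedly many of these contribute, and they lie in a fixed compact subset of $P_1$. The denominator is at least $1$. So the sections $\sigma_{k,\gamma}$ are uniformly $C^1$-bounded on $D$.

The sections $h_\gamma^{-1}\circ\sigma\circ\bar h_\gamma$ are also uniformly bounded on $D$, by Lemma 3.3. Hence, on $\bar U$,
$$|\sigma_k-\sigma|\le C\max_{\Gamma_k}\|g_\gamma\|\to0 .$$
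For large $k$, the set $\sigma_k(\bar U)$ thus lies in a fixed compact set on which $\Omega$ is negligible.

On this compact set write $\Omega=\theta\wedge\beta$, with $\beta$ involving only $da$ and $db$. At each point, $\beta$ is a bounded alternating $m$-form on the space of $m\times2$ matrices. It vanishes on every $m$-plane $\{c\,\ell^T:c\in\mathbb R^m\}$.

The map $X\mapsto uXg_\gamma$ scales one such $m$-plane by $s_1$ and sends it to another such plane. It scales the orthogonal complement by $s_2$. In an adapted orthonormal basis, the only coefficient of the pull-back of $\beta$ that carries the factor $s_1^m$ is therefore zero. By (5), in the coframe $(\theta,da,db)$,
$$|h_\gamma^*\Omega|\le C\,(s_1s_2)\,s_1^{m-1}s_2=Cs_1^ms_2^2 .$$
Together with the $C^1$ bound on $\sigma_{k,\gamma}$, this gives
$$\int_{U\cap\bar h_\gamma D}|\sigma_k^*\Omega|\le Cs_1^ms_2^2 .$$
Summing over $\Gamma_k$ and using Proposition 5.1, we get $\int_U\sigma_k^*\Omega\to0$.

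Finally, Stokes' theorem gives
$$0=\int_U\sigma_k^*d\alpha=\int_U(f\circ\sigma_k)\,dt\,da+\int_U\sigma_k^*\Omega .$$
Let $k\to\infty$. ∎

### 5.3. Exact forms with prescribed symbol

The next lemma is a local computation. It does not require $\infty\in\Lambda$.

**Lemma 5.4.** *Let $m\ge3$ and $\varphi\in C_c^\infty(N)$. There is an $m$-form $\alpha$, supported in $\operatorname{supp}\varphi$, such that $d\alpha$ is vertical with symbol $Y_1^m\varphi$.*

*Proof.* The operators $Y_\pm=Y_1\pm iY_2$ commute. Since $m\ge3$, every term in the expansion of $Y_1^m=2^{-m}(Y_++Y_-)^m$ is divisible by $Y_+^2$ or by $Y_-^2$. So $Y_1^m\varphi$ is a sum of terms
$$\ell_1^c\ell_2^{m-2-c}\,Y_\pm^2f,$$
where $f$ is complex-valued and supported in $\operatorname{supp}\varphi$. It suffices to realize each term by a complex form and then take real parts. By conjugation, we need only treat $Y_+$.

Put
$$\zeta=a_1+ia_2,\qquad\xi=b_1+ib_2,\qquad Z=X_1+iX_2,\qquad Z'=X_1'+iX_2',$$
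and
$$\lambda=\bigwedge_{j=3}^{c+2}da_j\wedge\bigwedge_{j=c+3}^{m}db_j,\qquad\eta=(Zf)\,d\zeta+(Z'f)\,d\xi .$$
With $\omega'=\sum_{j\ge3}da_j\wedge db_j$, we have
$$d\theta=\tfrac12(d\zeta\wedge d\bar\xi+d\bar\zeta\wedge d\xi)+\omega',\qquad\omega'\wedge\lambda=0 .$$
With $d'f=\sum_{j\ge3}\big((X_jf)\,da_j+(X_j'f)\,db_j\big)$, we have
$$df\equiv\tfrac12\big((Zf)\,d\bar\zeta+(Z'f)\,d\bar\xi\big)+d'f\pmod{\theta,\,d\zeta,\,d\xi}.$$

Each term of $d'f\wedge\lambda$ is a multiple of $\omega'\wedge\lambda_j$, where $\lambda_j$ is $\lambda$ with its factor of index $j$ omitted. So $d'f\wedge\lambda=-\omega'\wedge\eta'$ for a form $\eta'$ supported in $\operatorname{supp}f$. Define
$$\alpha=f\,d\zeta\wedge d\xi\wedge\lambda+\theta\wedge(\eta\wedge\lambda+d\zeta\wedge d\xi\wedge\eta').$$

By the identities above, the terms of $d\alpha$ without a factor $\theta$ cancel. What remains has the form
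$$d\alpha=-\theta\wedge d\eta\wedge\lambda+\theta\wedge d\zeta\wedge d\xi\wedge(\cdots).$$
The last term is negligible, because $d\zeta$ and $d\xi$ are linearly dependent on the span of $Y_1,\dots,Y_m$. Also $d\eta(Y_1,Y_2)=iY_+^2f$. So the symbol of $d\alpha$ is $-i\,\ell_1^c\ell_2^{m-2-c}\,Y_+^2f$, and $i\alpha$ is the required form. ∎

### 5.4. Proof of Theorem B

Let $W$ be given by Corollary 5.2, and let $x_0$ be the only plane of $\Lambda$ contained in it. Choose *auxiliary* coordinates on $V$, of the form used in §3.2, in which
$$x_0=\{(v,0,0)\},\qquad W=\{a_2=\dots=a_m=0\}.$$
The plane at infinity of these coordinates does not belong to $\Lambda$.

Let $w_0=(0,0,e_2)$. By Lemma 3.1, it lies in a plane $y\in\Lambda$, and $y\ne x_0$. By Witt's theorem, we can choose *main* coordinates in which $\infty=y$ and again $w_0=(0,0,e_2)$. Propositions 5.1 and 5.3 hold in the main coordinates, since their proofs allowed any coordinates with $\infty\in\Lambda$.

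In both systems, the submersion $\pi=(a,t)$ records the line $x\cap w_0^\perp$. So, on a small connected neighbourhood $\mathcal U$ of $x_0$ contained in both charts, the two forms $\Omega_0$ differ by a nowhere vanishing factor.

Work in the auxiliary coordinates. Write $a'=(a_2,\dots,a_m)$ and $b'=(b_2,\dots,b_m)$. By the choice of $W$, the set $\{a'=b'=0\}$ meets $\Lambda$ only at $x_0$.

Choose $\chi_0\ge0$ in $C_c^\infty(\mathcal U)$, equal to $1$ near $x_0$. The compact set $\Lambda\cap\operatorname{supp}d\chi_0$ misses $\{a'=b'=0\}$. We can therefore choose a smooth function $\chi_1(a',b')\ge0$, with $\chi_1(0,0)=1$, whose support misses that compact set.

Put $\chi=\chi_0\chi_1$. Near $\Lambda$ we have $X_1\chi=X_1'\chi=0$. Hence $\varphi=\chi\,a_1^m/m!$ satisfies
$$Y_1^m\varphi=\chi\,\ell_1^m$$
near $\Lambda$. By Lemma 5.4, there is a form $\alpha$, compactly supported in $\mathcal U$, such that $d\alpha-\chi\Omega_0$ is negligible near $\Lambda$.

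In the main coordinates, this says that $d\alpha-f\Omega_0$ is negligible near $\Lambda$, where $f$ does not change sign and $f(x_0)\ne0$. Proposition 5.3 gives $\int f\,d\mu_{e_1}=0$. This contradicts the full support of $\mu_{e_1}$.

So $\Gamma$ is not Zariski dense, and Lemma 3.2 completes the proof. ∎
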